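\documentclass{amsart}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CB}{\mathcal B}
\newcommand{\CL}{\mathcal L}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sym}{\mathrm{sym}^2}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\sumst}{\sideset{}{^*}\sum}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The fourth moment of symmetric square $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Lindel\"of hypothesis on average for the fourth moment of symmetric square $L$-functions of level one cusp forms, in both the spectral and the weight aspect. As applications, we show that a subconvex bound holds outside a very thin set of forms, and we bound the fourth moment of the quantum fluctuations of incomplete Eisenstein series. The proof combines a reciprocity formula for the twisted second moment with a large sieve inequality for Weyl sums over roots of quadratic congruences.
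\end{abstract}
\maketitle

\section{Introduction}

\subsection{Moments at the convexity barrier}
Every family of $L$-functions has a critical moment, for which the conjectured upper bound implies exactly the convexity bound for each member. For the Riemann zeta function and for Dirichlet $L$-functions this is the fourth moment, and the conjectured bound is classical. For families of higher degree the critical moment is usually out of reach.

We consider the degree three family of symmetric squares. Let $\CB$ be either the set of Hecke--Maa\ss{} cusp forms or the set of holomorphic Hecke cusp forms for $\Gamma=\mathrm{SL}_2(\Z)$. Define $t_f>0$ by requiring that $f$ has Laplace eigenvalue $\frac14+t_f^2$, respectively weight $t_f+1$. There are $\asymp T^2$ forms with $t_f\le T$, and $L(1/2,\sym f)$ has analytic conductor about $t_f^2$. So the critical moment is again the fourth, and we establish the conjectured bound for it.

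\begin{thm}\label{thm:main}
For every $\eps>0$ there is $C>0$ such that for all $T\geq 1$ and $t\in\R$
\[
\sum_{f\in\CB,\ t_f\le T}|L(1/2+it,\sym f)|^4\ll_\eps (1+|t|)^C\,T^{2+\eps}.
\]
\end{thm}

Lower moments have been studied extensively. Iwaniec and Michel \cite{IM01} bounded the second moment in the level aspect. Luo \cite{Lu12}, Lam \cite{La15}, and Khan and Young \cite{KY23} bounded it for $t_f$ in short intervals, in the last case of length $T^{1/5+\eps}$. Das and Khan \cite{DK18} treated the third moment on average over the weight. For the fourth moment, the second moment and convexity give the exponent $3$, and even a sharp bound for the absolute third moment gives only $5/2$ in this way. We know of no smaller exponent in the literature. The available large sieve inequalities for symmetric squares \cite{Yo23} are far from sufficient.

The work closest to ours concerns the second moment twisted by a Hecke eigenvalue $\lambda_f(b^2)$. In the weight aspect, Khan \cite{Kh10} evaluated it for $b\le T^{1-\eps}$. Balkanova and Frolenkov \cite{BF26} recently reached $b\le T^{5/4-\eps}$, using a Voronoi formula for Zagier's $L$-series and the Weil bound for Kloosterman sums of half-integral weight. Theorem \ref{thm:main} requires $b$ as large as $T^2$. There we cannot handle individual twists, and we exploit the sum over $b$ by means of Young's large sieve for rationals \cite{Yo24}.

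Theorem \ref{thm:main} does not break convexity for any given form, but it leaves very few possible exceptions. The following is immediate.

\begin{cor}
Let $0<\delta\le 1/2$. All but $O_\eps(T^{4\delta+\eps})$ forms $f\in\CB$ with $t_f\le T$ satisfy $|L(1/2,\sym f)|\le T^{1/2-\delta}$.
\end{cor}

A second application concerns quantum unique ergodicity. For $\psi\in C_c^\infty(0,\infty)$ let $E_\psi$ be the associated incomplete Eisenstein series.

\begin{cor}
For $L^2$-normalized Hecke--Maa\ss{} cusp forms $f$ we have
\[
\sum_{t_f\le T}\Big|\langle E_\psi,|f|^2\rangle-\frac3\pi\int_0^\infty\psi(y)\frac{dy}{y^2}\Big|^4\ll_{\psi,\eps}T^\eps .
\]
\end{cor}

Indeed, the difference is the integral of $\langle E(\cdot,\frac12+it),|f|^2\rangle$ against a rapidly decaying function of $t$. By Rankin--Selberg theory, Stirling's formula and \eqref{eq:omega} below, this inner product is $\ll(1+|t|)^{O(1)}t_f^{-1/2+\eps}|L(\frac12+it,\sym f)|$. Now apply H\"older's inequality and Theorem \ref{thm:main} in dyadic ranges. Luo and Sarnak \cite{LS95} proved the bound $T^{1+\eps}$ for the sum of squares. Their result also covers cuspidal observables, which we do not treat.

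\subsection{Main ideas and sketch}
In this sketch $t=0$, and we suppress weights and factors $T^\eps$. We replace two of the four $L$-values by $\sum_{b\le T^2}\tau(b)\lambda_f(b^2)b^{-1/2}$, where $\tau$ is the divisor function. The trace formula and three applications of Poisson summation, arranged as in \cite{KY23}, give roughly
\[
\sum_{t_f\asymp T}L(1/2,\sym f)^2\lambda_f(b^2)\approx\frac{T^2}{\sqrt b}+\frac{T^2}{b}\sum_{0<|D|\le b^2/T^2}L(1/2,\chi_D)^2\sum_{\substack{\nu\bmod 2b\\ \nu^2\equiv D\bmod 4b}}e\Big(\frac{\nu}{2b}\Big).
\]
Call the inner sum $W(D;b)$. In the critical range $b\asymp T^2$ we apply Cauchy--Schwarz in $D$ and Heath-Brown's bound for the fourth moment of $L(1/2,\chi_D)$. It remains to prove square root cancellation in the form
\[
\sum_{|D|\le T^2}\Big|\sum_{b\asymp T^2}\tau(b)W(D;b)\Big|^2\ll T^4 .
\]
The sum over $b$ is the $D$-th Fourier coefficient of a Poincar\'e series of weight $1/2$ with the extra coefficient $\tau(b)$. We apply Parseval and fold the horocycle into a fundamental domain. Then $b$ becomes the determinant of two primitive vectors $\bv,\bw$ of length about $T$, and the theta multiplier splits into a function of $\bv$ times a function of $\bw$. All that is left is the operator norm of the matrix $\tau(\det(\bv,\bw))$. After expanding $\tau$ in Ramanujan sums, we bound this norm by Young's inequality.

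Two points are hidden here. First, the mean value of $\tau$ makes the operator norm too large. We remove it by a zero in the kernel of the approximate functional equation. Second, one of the two Dirichlet $L$-functions initially appears with Euler factors at $p\mid b$ that depend on $\nu$. These cannot be estimated trivially, and we need the exact identity of Lemma \ref{lem:decouple}.

\subsection{Setup and notation}
\subsubsection{The symmetric square $L$-function}
The normalized Hecke eigenvalues $\lambda_f(n)$ are real and $O(n)$, and they satisfy
\begin{equation}\label{eq:hecke}
\lambda_f(m^2)\lambda_f(n^2)=\sum_{hd\mid(m,n)}\mu^2(d)\,\lambda_f\Big(\Big(\frac{mn}{h^2d}\Big)^2\Big).
\end{equation}
Put $L_f(s):=L(s,\sym f)=\zeta(2s)\sum_n\lambda_f(n^2)n^{-s}$. Let $L_\infty(s,\tau)$ be $\Gamma_\R(s)\Gamma_\R(s+2i\tau)\Gamma_\R(s-2i\tau)$ for Maa\ss{} forms and $\Gamma_\R(s+1)\Gamma_{\mathbb C}(s+\tau)$ for holomorphic forms. Then $L_\infty(s,t_f)L_f(s)$ is entire, bounded in vertical strips, and invariant under $s\mapsto1-s$ \cite{Sh75,GJ78}. By \cite{Iw90,HL94},
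\begin{equation}\label{eq:omega}
t_f^{-\eps}\ll\omega_f:=L_f(1)^{-1}\ll t_f^\eps .
\end{equation}

\subsubsection{Conventions}
We write $\fc_r(n)$ for the Ramanujan sum, so $|\fc_r(n)|\le(r,n)$. The entries of $\gamma\in\Gamma$ are denoted $\left(\begin{smallmatrix}a&*\\c&d\end{smallmatrix}\right)$, and $\Gamma_\infty$ is the group generated by $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Complex powers are principal.

We fix a small $\eps>0$ and take $T$ large. The letter $A$ is an arbitrarily large constant, and a term is negligible if it is $O_A(T^{-A})$. Implied constants may depend on $\eps$ and $A$. They may also depend polynomially on the complex parameters $t,\alpha,\alpha',s,s'$, and linearly on a $C^j$-norm of each of the test functions $Y$ and $V$. The degree and $j$ depend only on $\eps$, $A$ and the number of derivatives taken. We write $F\lle G$ for $F\ll T^{c\eps}G$ with an absolute constant $c$.

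\section{The trace formula}
We need the Kuznetsov and Petersson formulas in a common form. Let $\lambda_\tau(n)=\sum_{ad=n}(a/d)^{i\tau}$. These coefficients also satisfy \eqref{eq:hecke}.

\begin{lemma}\label{lem:trace}
Let $Y$ be smooth and supported in $[1/2,3]$. There are $\Delta\ll T^2$ and Schwartz functions $\Phi_\pm$, with seminorms bounded independently of $T$, such that with $\phi_\pm(x):=T^2x^{-1/2}\Phi_\pm(T^2/x)$ we have for all $m,n\geq 1$
\begin{multline*}
\sum_{f\in\CB}\omega_fY\Big(\frac{t_f}T\Big)\lambda_f(m)\lambda_f(n)+\frac1{2\pi}\int_\R Y\Big(\frac{|\tau|}T\Big)\frac{\lambda_\tau(m)\lambda_\tau(n)}{|\zeta(1+2i\tau)|^2}d\tau\\
=\delta_{m,n}\Delta+\sum_\pm\sum_{c\ge1}\frac{S(m,n;c)}{c}e\Big(\pm\frac{2\sqrt{mn}}c\Big)\phi_\pm\Big(\frac{4\pi\sqrt{mn}}c\Big)+O(T^{-A}mn).
\end{multline*}
The integral is omitted in the holomorphic case.
\end{lemma}

\begin{proof}
In the Maa\ss{} case, let $h$ be the convolution of $Y(|\tau|/T)$ with a fixed even function whose Fourier transform is smooth, compactly supported and equal to $1$ near $0$. Then $h$ is even and entire. In horizontal strips it decays rapidly with the distance from the support of $Y(|\tau|/T)$. On $\R$, all derivatives of $h(\tau)-Y(|\tau|/T)$ are $O((T+|\tau|)^{-A})$. We may therefore use $h$ on the left. Kuznetsov's formula \cite[Theorem 16.3]{IK04} gives $\delta_{m,n}\Delta+\sum_c c^{-1}S(m,n;c)\mathcal J(4\pi\sqrt{mn}/c)$, where
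\[
\mathcal J(x)=\frac i\pi\int_\R J_{2i\tau}(x)\frac{h(\tau)\tau\,d\tau}{\cosh\pi\tau}=\frac1{\pi^2}\int_\R\cos(x\cosh v)\int_\R e^{2i\tau v}h(\tau)\tau\tanh(\pi\tau)\,d\tau\,dv .
\]
In the holomorphic case, Petersson's formula \cite[Proposition 14.5]{IK04} gives the same expression with
\[
\mathcal J(x)=\frac1\pi\sum_{k\text{ even}}i^{-k}(k-1)Y\Big(\frac{k-1}T\Big)J_{k-1}(x)=-\frac1{2\pi^2}\int_\R\sin(x\cos v)\int_\R e^{i\tau v}\tau Y\Big(\frac\tau T\Big)d\tau\,dv .
\]
By Weil's bound it suffices to show that $\mathcal J(x)=\sum_\pm e^{\pm ix}\phi_\pm(x)+O(T^{-A}\min(1,x))$.

For $x\le1$ every term is $O(T^{-A}x)$. For $\mathcal J$ this follows from the power series of the Bessel function, after moving the contour down to $\Im\tau=-A\in\Z$ in the Maa\ss{} case.

Let $x\ge1$. Up to a negligible error, $\mathcal J(x)$ is a sum of two integrals
\[
T^2\int_\R e^{\pm ixC(v)}\chi(v)\int_\R Y_1(\xi)e^{iT\xi v}d\xi\,dv .
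\]
Here $C$ is $\cosh$ or $\cos$, $\chi$ is a cutoff to $[-1,1]$ equal to $1$ near $0$, and $Y_1$ is smooth and supported in $\frac12\le|\xi|\le6$. Substitute $y=2\sinh(v/2)$, respectively $y=2\sin(v/2)$, so that $C(v)-1=\pm y^2/2$. Each integral becomes $e^{\pm ix}T^2\int e^{\pm ixy^2/2}G(Ty)dy$, with independent signs, where $G$ has bounded Schwartz seminorms. By Plancherel this is a constant times
\[
e^{\pm ix}T^2x^{-1/2}\int_\R e^{\mp iT^2\eta^2/2x}\hat G(\eta)d\eta,\qquad \hat G(\eta)=T\int_\R Y_1(\xi)\int_\R\chi(v)e^{iT(\xi v-\eta y(v))}dv\,d\xi .
\]
Integration by parts in $v$ shows that $\hat G(\eta)$ is negligible for $|\eta|\le1/4$. After we smoothly remove a neighborhood of $\eta=0$, the $\eta$-integral is a Schwartz function of $T^2/x$.
\end{proof}

For $\phi=\phi_\pm$, the Mellin transform $\tilde\phi(w)=\int_0^\infty\phi(x)x^{w-1}dx$ is holomorphic in $\Re w<1/2$. In closed substrips it satisfies
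\begin{equation}\label{eq:mellin}
\tilde\phi(w)\ll T^{1+2\Re w}(1+|w|)^{-A}.
\end{equation}

\section{Large sieve preliminaries}
We quote two results. The first is the large sieve for rationals.

\begin{lemma}[{\cite[Theorem 1.3]{Yo24}}]\label{lem:young}
Let $N,Q\ge1$. For complex numbers $z_{x,y}$ indexed by coprime integers with $0<|xy|\le N$,
\[
\sum_{q\le Q}\ \sumst_{\chi\bmod q}\Big|\sum_{x,y}z_{x,y}\chi(x)\overline\chi(y)\Big|^2\ll(Q^2+N)^{1+\eps}\sum_{x,y}|z_{x,y}|^2,
\]
where $\chi$ runs over primitive characters.
\end{lemma}

The second concerns quadratic characters. For $D,j\in\Z$ and $c\ge1$ define
\[
W(D,j;c):=\sum_{\substack{\nu\bmod2c\\\nu^2\equiv D\bmod4c}}e\Big(\frac{j\nu}{2c}\Big),\qquad
W^*(D,j;c):=\frac1c\sum_{\substack{\nu\bmod2c\\\nu^2\equiv D\bmod4}}e\Big(\frac{j\nu}{2c}\Big)\fc_c\Big(\frac{\nu^2-D}4\Big).
\]
Both vanish unless $D\equiv0,1\bmod4$, and all sums over $D$ are restricted accordingly. Opening the Ramanujan sum as a sum over divisors gives
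\begin{equation}\label{eq:WW}
W^*(D,j;c)=\sum_{\ell\mid(c,j)}\mu(\ell)W(D,j/\ell;c/\ell).
\end{equation}
Zagier's $L$-series is
\[
\CL_D(s):=\zeta(2s)\sum_c\frac{W^*(D,0;c)}{c^s}=\frac{\zeta(2s)}{\zeta(s)}\sum_c\frac{W(D,0;c)}{c^s}.
\]
By \cite[Proposition 3]{Za77} we have $\CL_0(s)=\zeta(2s-1)$. For $D=D_0n^2$ with $D_0$ fundamental or $1$, we have
\[
\CL_D(s)=L(s,\chi_{D_0})\sum_{d\mid n}\mu(d)\chi_{D_0}(d)d^{-s}\sigma_{1-2s}(n/d).
\]
In particular $(s-1)\CL_D(s)$ is entire. For fixed $\Re s\in[1/2,1)$, Heath-Brown \cite[Theorem 2]{HB95} showed that $\sum_{|D_0|\le K}|L(s,\chi_{D_0})|^4\ll(K(1+|s|))^{1+\eps}$. Summing over $n$ gives the following.

\begin{lemma}\label{lem:HB}
For $\Re s=\frac12+\eps$ and $K,m\ge1$ we have $\sum_{0<|D|\le K}|\CL_{Dm^2}(s)|^4\ll K^{1+\eps}m^\eps$.
\end{lemma}

\section{Approximate functional equation}
We write a product of two $L$-values in terms of Ramanujan sums. For the divisor function itself, an expansion of this kind is used in \cite{Yo11}, as is the device of cancelling poles by zeros of the kernel. Put
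\[
Z(u,v):=\zeta(1+2u)\zeta(1+2v)\zeta(1+u+v)\zeta(1+u-v)\frac{\zeta(\frac32+u)}{\zeta(3+2u)},\qquad
\kappa_r:=\prod_{p\mid r}\frac{1+p^{-1/2-v}}{1+p^{-3/2-u}}.
\]

\begin{lemma}\label{lem:ram}
For $\Re u>\Re v>3$,
\[
L_f(\tfrac12+u)L_f(\tfrac12+v)=Z(u,v)\sum_{r,b\ge1}\frac{\kappa_r\,\fc_r(b)\lambda_f(b^2)}{r^{1+u-v}\,b^{1/2+v}}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:hecke}, the left side is $\zeta(1+2u)\zeta(1+2v)\zeta(1+u+v)\sum_b\lambda_f(b^2)b^{-1/2-v}\sum_{q\mid b}g(q)$. Here $g$ is the Dirichlet convolution of $n^{v-u}$ and $\mu^2(n)n^{-1/2-u}$, that is, $g(q)=q^{v-u}\prod_{p\mid q}(1+p^{-1/2-v})$. Insert $\one_{q\mid b}=q^{-1}\sum_{r\mid q}\fc_r(b)$. Comparing Euler factors,
\[
\sum_{q\equiv0\bmod r}\frac{g(q)}q=\zeta(1+u-v)\frac{\zeta(\frac32+u)}{\zeta(3+2u)}\frac{\kappa_r}{r^{1+u-v}}.\qedhere
\]
\end{proof}

From now on the shifts $\alpha,\alpha'$ satisfy
\begin{equation}\label{eq:shifts}
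|\Re\alpha|,|\Re\alpha'|\le\eps/2,\qquad|\Im\alpha|,|\Im\alpha'|\le2T^{1/4}.
\end{equation}
Define
\[
\mathcal G_\alpha(u,\tau):=\frac{L_\infty(\frac12+u,\tau)}{L_\infty(\frac12+\alpha,\tau)}\Big(\frac{e^{(u-\alpha)^2}}{u-\alpha}+\frac{e^{(u+\alpha)^2}}{u+\alpha}\Big).
\]
For $T/2\le\tau\le3T$ and $\eps\le\Re u\le A$ we have
\begin{equation}\label{eq:Gbound}
T^j\partial_\tau^j\mathcal G_\alpha(u,\tau)\ll T^{\Re u+\eps}(1+|u|)^{O_{j,A}(1)}\exp\big(-\tfrac12(|\Im u|-|\Im\alpha|)^2\big).
\end{equation}
This is Stirling's formula for $|\Im u|\le T^{1/2}$. For larger $|\Im u|$ the Gaussian dominates all other factors.

Fix a smooth $V_0$ supported in $[1/2,2]$ with $\sum_BV_0(b/B)=1$ for $b\ge1$. Here and in the next lemma, $R$ and $B$ run over $1,2,4,\dots$.

\begin{lemma}\label{lem:afe}
For $T/2\le t_f\le3T$, the product $(\alpha^2-\alpha'^2)L_f(\frac12+\alpha)L_f(\frac12+\alpha')$ equals, up to a negligible error,
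\[
\sum_{R\le T^{1+\eps}}\sum_{B\le RT^{1+\eps}}\int_{(\eps)}\int_{(\eps)}(u^2-v^2)Z(u,v)\mathcal G_\alpha(u,t_f)\mathcal G_{\alpha'}(v,t_f)\sum_{\frac R2<r\le R}\sum_bV_0\Big(\frac bB\Big)\frac{\kappa_r\fc_r(b)\lambda_f(b^2)}{r^{1+u-v}b^{1/2+v}}\frac{du\,dv}{(2\pi i)^2}.
\]
\end{lemma}

\begin{proof}
The function $(u^2-v^2)L_\infty(\frac12+u,t_f)L_f(\frac12+u)L_\infty(\frac12+v,t_f)L_f(\frac12+v)$ is entire and even in each variable. By the residue theorem, the product in question is therefore
\[
\int_{(4)}\int_{(5)}(u^2-v^2)L_f(\tfrac12+u)L_f(\tfrac12+v)\mathcal G_\alpha(u,t_f)\mathcal G_{\alpha'}(v,t_f)\frac{du\,dv}{(2\pi i)^2}.
\]
Insert Lemma \ref{lem:ram} and split $r$ and $b$ dyadically. The factor $u^2-v^2$ cancels the pole of $\zeta(1+u-v)$. So in each piece the two contours move independently in $\Re u,\Re v\ge\eps$, and by \eqref{eq:Gbound} the piece is
\[
\ll(TRB)^{O(1)}(T/R)^{\Re u}(TR/B)^{\Re v},
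\]
where the exponent $O(1)$ is absolute. Take $\Re u=A$ if $R>T^{1+\eps}$, take $\Re v=A$ if $B>RT^{1+\eps}$, and otherwise take real part $\eps$. The pieces not listed in the lemma then have a negligible sum.
\end{proof}

\section{Gau\ss{} sums and Weyl sums}
\subsection{The theta multiplier}
Let $\vartheta$ be the column vector with entries $\vartheta_\mu(z)=\sum_{\nu\equiv\mu\bmod2}e(\nu^2z/4)$ for $\mu\in\Z/2\Z$. Define $2\times2$ matrices $\rho(\gamma)$ by
\[
\vartheta(\gamma z)=(cz+d)^{1/2}\rho(\gamma)\vartheta(z).
\]
We have $\rho(\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right))=\operatorname{diag}(e(\mu^2/4))$. For $c>0$, Poisson summation gives
\begin{equation}\label{eq:rho}
(2ic)^{1/2}\rho_{\mu,\mu'}(\gamma)=\sum_{\substack{\nu\bmod2c\\\nu\equiv\mu\bmod2}}e\Big(\frac{a\nu^2+2\nu\mu'+d\mu'^2}{4c}\Big)=\sum_{\substack{\nu\bmod2c\\\nu\equiv\mu'\bmod2}}e\Big(\frac{d\nu^2+2\nu\mu+a\mu^2}{4c}\Big)
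\end{equation}
for any integer representatives $\mu,\mu'$. The second form follows from the first by substituting $\nu=\mu+2dy$ with $y$ modulo $c$. The map $\rho$ is multiplicative up to sign and unitary on the generators, so every $\rho(\gamma)$ is unitary.

Summing \eqref{eq:rho} over $d$ gives a form of the identities of Sali\'e and Kohnen \cite{Ko85}. For $D\equiv0,1\bmod4$,
\begin{equation}\label{eq:salie}
\sumst_{d\bmod c}\rho_{D,j}(\gamma)e\Big(-\frac{aD+dj^2}{4c}\Big)=\sumst_{d\bmod c}\rho_{j,D}(\gamma)e\Big(-\frac{aj^2+dD}{4c}\Big)=\Big(\frac c{2i}\Big)^{1/2}W^*(D,j;c).
\end{equation}

\subsection{Separating the modulus from the $L$-function}
Put $\Pi_s(b):=\prod_{p\mid b}(1+p^{-s})$.

\begin{lemma}\label{lem:decouple}
For $(g,b)=1$ and $\Re s>2$,
\[
\zeta(2s)\Pi_s(b)\sum_{u\ge1}\frac{W^*(D,gu;ub)}{u^s}=\sum_{m\mid b,\ m^2\mid D}m^{1-s}\CL_{D/m^2}(s)\,W^*\Big(\frac D{m^2},g;\frac bm\Big).
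\]
\end{lemma}

\begin{proof}
For a nonzero integral form $Q=[b,\nu,c]=bx^2+\nu xy+cy^2$ of discriminant $D$, and $X=p^{-s}$, let
\[
A_p(Q):=\sum_{j\ge0}X^j\#\{x\bmod p^j:p^j\mid Q(x,1)\}.
\]
Let $P_p(Q)$ be the analogous series counting zeros on $\mathbb P^1(\Z/p^j\Z)$. Let $Z_p(D)$ be the value of $A_p$ at a form $[1,*,*]$ of discriminant $D$. It is unchanged when $D$ is multiplied by a square prime to $p$, and $\prod_pZ_p(D)=\zeta(s)\CL_D(s)/\zeta(2s)$.

We use \eqref{eq:WW}, and write a root modulo $2ub$ as $\nu+2bx$. This gives
\begin{equation}\label{eq:dec1}
\zeta(s)\sum_u\frac{W^*(D,gu;ub)}{u^s}=\sum_u\frac{W(D,gu;ub)}{u^s}=\sum_{\substack{Q=[b,\nu,c],\ \nu\bmod2b\\\nu^2-4bc=D}}e\Big(\frac{g\nu}{2b}\Big)\prod_pA_p(Q).
\end{equation}

If $p\nmid b$, then $A_p(Q)=P_p(Q)=Z_p(D)$. A form not divisible by $p$ is $\Gamma$-equivalent to one with $p\nmid b$, so $P_p(Q)=Z_p(D)$ whenever $p\nmid Q$. Direct counting shows
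\[
P_p(pQ)=1+X+pXP_p(Q),\qquad Z_p(p^2D)=1+X+pX^2Z_p(D).
\]
By induction on the power of $p$ dividing $Q$,
\[
P_p(Q)=Z_p(D)+(1-X)\sum_{i\ge1}(pX)^i\one_{p^i\mid Q}Z_p(D/p^{2i}).
\]

Now let $p\mid b$ and $Q_p:=[pc,\nu,b/p]$. Separating the points $(1:py)$ from the points $(x:1)$ gives $P_p(Q)=A_p(Q)+XA_p(Q_p)$. Since $(Q_p)_p=Q$, we also have $P_p(Q_p)=A_p(Q_p)+XA_p(Q)$. Solving for $A_p(Q)$,
\[
(1+X)A_p(Q)=\sum_{i\ge0}(pX)^i\one_{p^i\mid Q}Z_p(D/p^{2i})-X\sum_{i\ge1}(pX)^i\one_{p^i\mid Q_p}Z_p(D/p^{2i}).
\]

Multiply \eqref{eq:dec1} by $\Pi_s(b)$, insert this for each $p\mid b$, and expand. Consider a term containing a factor $\one_{p^i\mid Q_p}$ with $i\ge1$. This condition says $p^{i+1}\mid b$, $p^i\mid\nu$ and $p^{i-1}\mid c$. The substitution $(\nu,c)\mapsto(\nu+2b/p,\,c+\nu/p+b/p^2)$ preserves it, and it preserves $D$ and the conditions at all other primes. It multiplies $e(g\nu/2b)$ by $e(g/p)\ne1$, so the term sums to zero.

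The remaining terms are indexed by $m\mid b$ and carry the condition $m\mid Q$. Writing $Q=mQ_1$, they contribute
\[
m^{1-s}\frac{\zeta(s)}{\zeta(2s)}\CL_{D/m^2}(s)\,W(D/m^2,g;b/m).
\]
Finally, $W=W^*$ here because $(g,b)=1$.
\end{proof}

\section{Key lemmata}
\subsection{Ramanujan sums of determinants}
Let $\mathcal V(N)$ be the set of primitive $(x,y)\in\Z^2$ with $|xy|\le N$. For $N\ge1$ it has $O(N^{1+\eps})$ elements.

\begin{lemma}\label{lem:det}
Let $N_1,N_2,R\ge1$, $\ell\in\Z_{>0}$ and $|\xi_r|\le1$. Put $\beta(b)=\one_{\ell\mid b}\sum_{r\le R}\xi_r\fc_r(b)$. The matrix $\beta(\det(\bv,\bw))$, with $\bv\in\mathcal V(N_1)$ and $\bw\in\mathcal V(N_2)$, has operator norm
\[
\ll\big((N_1+R^2)(N_2+R^2)\big)^{1/2+\eps},
\]
uniformly in $\ell$.
\end{lemma}

\begin{proof}
We have $\ell\mid\det(\bv,\bw)$ exactly when $\bv$ and $\bw$ define the same point of $\mathbb P^1(\Z/\ell\Z)$. This condition only selects diagonal blocks, so we may assume $\ell=1$. We have $\beta(b)\ll R|b|^\eps$ for $b\ne0$, and $\beta(0)\ll R^2$. Hence the four rows and four columns with $xy=0$ are acceptable, and we discard them.

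Fix a prime $p$. For $i\ge0$ and a character $\chi$ modulo a positive power of $p$, define functions of $(x,y)$ by
\[
A_i=\one_{p^i\mid x},\qquad B_i=\one_{p^i\mid y},\qquad F_{i,\chi}=A_i\,\chi(x/p^i)\overline\chi(y),\qquad F_{-i,\chi}=B_i\,\chi(x)\overline\chi(y/p^i).
\]
Write $[F]$ for the kernel $F(\bv)\overline{F(\bw)}$. Sorting by the valuation of $x/y$ and using orthogonality, we get for $j\ge1$
\[
p^j\one_{p^j\mid\det(\bv,\bw)}=p^j[A_j]+p^j[B_j]+\frac p{p-1}\sum_{|i|<j}p^{|i|}\sum_{\chi\bmod p^{j-|i|}}[F_{i,\chi}].
\]
Since $\fc_{p^j}(b)=p^j\one_{p^j\mid b}-p^{j-1}\one_{p^{j-1}\mid b}$, it follows that
\[
\fc_{p^j}(\det(\bv,\bw))=\frac p{p-1}\sum_{|i|<j}p^{|i|}\sumst_{\chi\bmod p^{j-|i|}}[F_{i,\chi}]+\mathcal R_j,
\]
where
\begin{align*}
\mathcal R_1&=p[A_1]+p[B_1]+\tfrac p{p-1}[1-A_1-B_1]-[1],\\
\mathcal R_j&=\sum_{F\in\{A,B\}}\Big(p^j[F_j]-p^{j-1}[F_{j-1}]+\tfrac{p^j}{p-1}[F_{j-1}-F_j]\Big)\qquad(j\ge2).
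\end{align*}
In both cases $\mathcal R_j$ is a combination of products $F(\bv)F'(\bw)$ with coefficients of absolute value at most $2$, where $F$ and $F'$ are among
\[
p^{j/2}A_j,\qquad p^{j/2}B_j,\qquad p^{j/2-1}A_{j-1},\qquad p^{j/2-1}B_{j-1}.
\]

Take the product over $p^j\,\|\,r$. We obtain $\fc_r(\det(\bv,\bw))=\sum_{F,F'\in\mathcal F_r}m_r(F,F')F(\bv)\overline{F'(\bw)}$ with a matrix $m_r$ of norm at most $8^{\omega(r)}$. Up to constants of modulus one, the members of $\mathcal F_r$ are functions
\[
\Big(\frac{x_0y_0}{d}\Big)^{1/2}\one_{x_0\mid x}\one_{y_0\mid y}\,\chi(x/x_0)\overline\chi(y/y_0),\qquad r=x_0y_0dq,\quad\chi\text{ primitive modulo }q,
\]
and each tuple $(x_0,y_0,d,\chi)$ occurs at most once. Apply Lemma \ref{lem:young} to $(x/x_0,y/y_0)$. For any coefficients $z_\bv$ on $\mathcal V(N)$ we find
\[
\sum_{r\le R}\sum_{F\in\mathcal F_r}\Big|\sum_\bv z_\bv F(\bv)\Big|^2\ll\sum_{d\le R}\sum_{x_0,y_0}\frac{x_0y_0}d\Big(\frac{R^2}{x_0^2y_0^2}+\frac N{x_0y_0}\Big)^{1+\eps}\sum_{x_0\mid x,\ y_0\mid y}|z_{\bv}|^2 .
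\]
By the divisor bound this is $\ll(N+R^2)^{1+2\eps}\sum|z_\bv|^2$. The lemma follows by Cauchy--Schwarz over $r$ and $F$, on renaming $\eps$.
\end{proof}

\subsection{A large sieve for Weyl sums}
Weyl sums with moduli in a fixed progression are usually treated by Poincar\'e series and spectral theory on $\Gamma_0(q)$; see \cite{DFI95}. We instead treat all levels at once, and we use no spectral theory.

\begin{lemma}\label{lem:weyl}
Let $\beta$ be as in Lemma \ref{lem:det}. Let $1\le K\le B^2$ and $g\in\Z_{>0}$, and let $V$ be smooth and supported in $[1/4,4]$. Then
\[
\sum_{|D|\le K}\Big|\sum_bV\Big(\frac bB\Big)\beta(b)W^*(D,g;b)\Big|^2\ll(BR)^\eps\|V\|_{C^5}^2\Big(1+\frac{g^2K}{B^2}\Big)^{10}B\,(K+R^2)\Big(\frac{B^2}K+R^2\Big).
\]
\end{lemma}

\begin{proof}
Put $V_1(x)=x^{-1/2}V(x)$ and $N=B^2/K$. By \eqref{eq:salie}, the sum over $b$ is $(2i/B)^{1/2}S(D)$, where
\[
S(D):=\sum_c\beta(c)V_1\Big(\frac cB\Big)\sumst_{d\bmod c}\rho_{g,D}(\gamma)e\Big(-\frac{ag^2+dD}{4c}\Big).
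\]
Fix a smooth $U\ge0$ of integral $1$ supported in $[-\frac12,\frac12]$. Let $\check U(\kappa)=\int U(x)e(\kappa x/4)dx$, so that $|\check U(\kappa)|\ge2^{-1/2}$ for $|\kappa|\le1$. Let $\rho_g(\gamma)$ be the $g$-th row of $\rho(\gamma)$, and define the row vector
\[
\mathcal P(x+iy):=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma,\ c>0}\beta(c)V_1\Big(\frac cB\Big)U\Big(\frac{x+d/c}y\Big)e\Big(-\frac{ag^2}{4c}\Big)\rho_g(\gamma).
\]
By Poisson summation in $d$ modulo $c$, its $\mu$-th entry is $y\sum_{D\equiv\mu^2\bmod4}\check U(Dy)S(D)e(-Dx/4)$. Let $\mathcal F$ be the standard fundamental domain, with hyperbolic measure $dz$. Parseval's identity and folding give
\begin{equation}\label{eq:fold}
\frac1K\sum_{|D|\le K}|S(D)|^2\ll\int_{1/2K}^{1/K}\int_0^1\|\mathcal P(x+iy)\|^2\frac{dx\,dy}{y^2}\le\int_{\mathcal F}\sum_{\substack{\sigma\in\Gamma_\infty\backslash\Gamma\\ \frac1{2K}\le\Im\sigma z\le\frac1K}}\|\mathcal P(\sigma z)\|^2dz .
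\end{equation}

Fix $z\in\mathcal F$. For $\bv=(v_1,v_2)$ put $\hat\bv=(v_1z+v_2)/\sqrt{\Im z}$. Then
\[
|\hat\bv|^2\gg v_1^2\Im z+v_2^2/\Im z\geq 2|v_1v_2|.
\]
Let $\bv$ be the bottom row of $\sigma$, so that $K\le|\hat\bv|^2\le2K$. In the sum defining $\mathcal P(\sigma z)$, put $\tau=\gamma\sigma$, let $\bw$ be the bottom row of $\tau$, and put $\eta=\hat\bw\overline{\hat\bv}/B$. Then $c\,\sigma z+d=\hat\bw/\hat\bv$, and hence
\[
c=\det(\bw,\bv)=B\Im\eta,\qquad\frac{\Re\sigma z+d/c}{\Im\sigma z}=\frac{\Re\eta}{\Im\eta},\qquad\frac ac=\Re\tau z+\frac{|\hat\bv|^2}{B^2}\frac{\Re(1/\eta)}{\Im\eta}.
\]
The weights $V_1$ and $U$ confine $\eta$ to a fixed compact subset of the upper half plane, so $|\hat\bw|^2\asymp N$.

Put $J(\tau)=(\hat\bw/|\hat\bw|)^{1/2}\rho(\tau)$ and $J(\sigma)=(\hat\bv/|\hat\bv|)^{1/2}\rho(\sigma)$. These matrices are unitary. Computing $\vartheta(\tau z)$ in two ways shows that
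\[
\rho(\gamma)=(\eta/|\eta|)^{-1/2}J(\tau)J(\sigma)^{-1}.
\]
The $g$-th row of $e(-g^2\Re(\tau z)/4)J(\tau)$ is a unit vector $\mathbf u_\bw$ that depends only on $\bw$ and $z$. We conclude that
\[
\mathcal P(\sigma z)J(\sigma)=\sum_{\bw\text{ primitive}}\beta(\det(\bw,\bv))\,\Omega\Big(\frac{\hat\bv}{\sqrt K},\frac{\hat\bw}{\sqrt N}\Big)\mathbf u_\bw .
\]
Here $\Omega$ is the product of $V_1(\Im\eta)U(\Re\eta/\Im\eta)(\eta/|\eta|)^{-1/2}$, the phase coming from the second term of $a/c$, and a smooth cutoff to $|\hat\bv|\asymp\sqrt K$. It is supported in a fixed compact subset of $\mathbb C^2$, and $\|\Omega\|_{C^5}\ll\|V\|_{C^5}(1+g^2K/B^2)^5$.

We restrict $\bw$ to $|\hat\bw|^2\ll N$ and separate $\bv$ from $\bw$ by Fourier inversion on $\mathbb C^2=\R^4$, at the cost of a factor $\|\Omega\|_{C^5}$. Uniformly in $z$ we have $\bv\in\mathcal V(O(K))$ and $\bw\in\mathcal V(O(N))$. Also $\sum_\bw\|\mathbf u_\bw\|^2\ll N^{1+\eps}$. By Lemma \ref{lem:det}, the last integrand in \eqref{eq:fold} is
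\[
\ll(BR)^\eps\|\Omega\|_{C^5}^2(K+R^2)(N+R^2)N .
\]
Since $\mathcal F$ has finite area and $KN/B=B$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
\subsection{Reduction to a twisted second moment}
Put
\[
P(s,s'):=(s-s')(s-1)(s'-1)(s+s'-2),\qquad M(b;s,s'):=\sum_{f\in\CB}\omega_fY\Big(\frac{t_f}T\Big)L_f(s)L_f(s')\lambda_f(b^2).
\]

\begin{prop}\label{prop:twist}
Let $Y$ and $V$ be smooth and supported in $[1/2,3]$ and $[1/2,2]$, respectively. Let $1\le R\le T^{1+\eps}$, $1\le B\le RT^{1+\eps}$ and $|\xi_r|\le1$, and put
\[
\beta(b):=V\Big(\frac bB\Big)\frac1R\sum_{r\le R}\xi_r\fc_r(b).
\]
If $s_0=\frac12+\alpha$ and $s_0'=\frac12+\alpha'$ with $\alpha,\alpha'$ as in \eqref{eq:shifts}, then
\[
P(s_0,s_0')\sum_b\frac{\beta(b)}{\sqrt b}M(b;s_0,s_0')\lle T^2 .
\]
\end{prop}

We first deduce Theorem \ref{thm:main}. By the convexity bound we may assume $|t|\le T^{1/4}$, and it suffices to treat $T\le t_f\le2T$. Fix a smooth $Y_0\ge\one_{[1,2]}$ supported in $[1/2,3]$.

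In $|L_f(\frac12+\alpha)L_f(\frac12+\alpha')|^2$ we expand one pair of factors by Lemma \ref{lem:afe}. The other pair is $L_f(\frac12+\bar\alpha)L_f(\frac12+\bar\alpha')$. For fixed $R,B,u,v$ we apply Proposition \ref{prop:twist} at $\bar\alpha,\bar\alpha'$ with
\[
Y(y)=Y_0(y)\mathcal G_\alpha(u,Ty)\mathcal G_{\alpha'}(v,Ty),\qquad V(x)=V_0(x)x^{-v}.
\]
The coefficients $\one_{r>R/2}\kappa_rr^{v-u}R/r$ are $\lle1$. By \eqref{eq:Gbound} we can integrate over $u$ and $v$. Since $|P(\frac12+\bar\alpha,\frac12+\bar\alpha')|\gg|\alpha-\alpha'|$, we obtain
\begin{equation}\label{eq:shifted}
|\alpha-\alpha'|^2|\alpha+\alpha'|\sum_{T\le t_f\le2T}\omega_f|L_f(\tfrac12+\alpha)L_f(\tfrac12+\alpha')|^2\lle T^2 .
\end{equation}

Let $\delta=1/\log T$. Put $\delta'=3\delta$ if $|t|\ge10\delta$, and $\delta'=30\delta$ otherwise. On the circles $|\alpha-it|=\delta$ and $|\alpha'-it|=\delta'$ we have $|\alpha\pm\alpha'|\ge\delta$. By subharmonicity, $|L_f(\frac12+it)|^4$ is at most the mean of $|L_f(\frac12+\alpha)L_f(\frac12+\alpha')|^2$ over these circles. So \eqref{eq:shifted} and \eqref{eq:omega} give Theorem \ref{thm:main}, on renaming $\eps$.

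The rest of the paper proves Proposition \ref{prop:twist}. Note that $\beta(b)\lle1$ and $B\le T^{2+2\eps}$.

\subsection{The continuous spectrum and the diagonal}
Let $\mathcal K(w)=T^{3w}e^{w^2}/w$. For $t_f\asymp T$ and $\Re s=-A$, the functional equation gives $L_f(s)\ll T^{1+2A}$. Moving both contours far to the left, we see that $P(s_0,s_0')M(b;s_0,s_0')$ equals
\begin{equation}\label{eq:long}
\int_{(4)}\int_{(5)}P(s,s')M(b;s,s')\mathcal K(s-s_0)\mathcal K(s'-s_0')\frac{ds\,ds'}{(2\pi i)^2}
\end{equation}
up to a negligible error. Here $\Re s=5$ and $\Re s'=4$.

We will split $M$ into several terms and move the contours in each term to $\Re s=\Re s'=\frac12+\eps$. On these \emph{final lines} the factors $\mathcal K$ are $\lle1$ and have Gaussian decay. Call a term $\mathcal T(b;s,s')$ \emph{small} if $P\mathcal T$ continues holomorphically, with polynomial growth, to $\frac12+\eps\le\Re s,\Re s'\le5$ and is $\lle T^2b^{-1/2}$ on the final lines. Small terms contribute $\lle T^2$ to the proposition.

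By \eqref{eq:hecke},
\[
L_f(s')\lambda_f(b^2)=\zeta(2s')\sum_{b=hb_1}h^{-s'}\Pi_{s'}(b_1)\sum_n\frac{\lambda_f(b_1^2n^2)}{n^{s'}}.
\]
Lemma \ref{lem:trace} therefore gives, up to a negligible error,
\begin{equation}\label{eq:M}
M(b;s,s')+\mathcal E(b)=\zeta(2s)\zeta(2s')\sum_{b=hb_1}\frac{\Pi_{s'}(b_1)}{h^{s'}}\Big(\frac{\Delta\,\zeta(s+s')}{b_1^s}+\mathcal O_+(b_1)+\mathcal O_-(b_1)\Big),
\end{equation}
where
\[
\mathcal O_\pm(b):=\sum_{m,n,c\geq1}\frac{S(m^2,b^2n^2;c)}{m^sn^{s'}c}e\Big(\pm\frac{2bmn}c\Big)\phi_\pm\Big(\frac{4\pi bmn}c\Big).
\]
The term $\mathcal E$ occurs only for Maa\ss{} forms, and it equals
\[
\mathcal E(b)=\frac{\zeta(s)\zeta(s')}{2\pi}\int_\R Y\Big(\frac{|\tau|}T\Big)\lambda_\tau(b^2)\frac{\prod_\pm\zeta(s\pm2i\tau)\zeta(s'\pm2i\tau)}{|\zeta(1+2i\tau)|^2}d\tau .
\]

For fixed $\tau$ we move the contours in the contribution of $\mathcal E$ to the final lines. The poles at $s=1$ and $s'=1$ are cancelled by $P$. The residues at $1\pm2i\tau$ are negligible, because $|\tau|\ge T/2$ and $\mathcal K$ has Gaussian decay. On the final lines, the fourth moment of $\zeta$ gives $\mathcal E(b)\lle T$. Hence $\mathcal E$ contributes $\lle TB^{1/2}\lle T^2$.

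The term containing $\Delta$ in \eqref{eq:M} is small. The contribution of $\mathcal O_-$ is the complex conjugate of an expression of the same shape as the contribution of $\mathcal O_+$. So we only treat $\mathcal O:=\mathcal O_+$, and we write $\phi=\phi_+$.

\subsection{Dualizing the sums over $m$ and $n$}
Let $G(a,j;c)=\sum_{x\bmod c}e((ax^2+jx)/c)$. With $ad\equiv1\bmod c$ we have
\begin{equation}\label{eq:square}
S(m^2,b^2n^2;c)e\Big(\frac{2bmn}c\Big)=\sumst_{d\bmod c}e\Big(\frac{a(m+dbn)^2}c\Big)=\frac1c\sumst_{d\bmod c}\ \sum_{j\bmod c}G(a,j;c)e\Big(-\frac{j(m+dbn)}c\Big).
\end{equation}
Insert the Mellin inversion formula for $\phi$ on $\Re w=-5/2$, where everything converges absolutely. For fixed $c$, the sum over $m$ and $n$ is a finite combination of products of periodic zeta functions at $s+w$ and $s'+w$. We move the contour to $\Re w=-21/4$, crossing poles at $w=1-s$ and $w=1-s'$. This gives
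\[
\mathcal O(b)=\mathcal R(b)+\mathcal R'(b)+\mathcal D(b),
\]
where $\mathcal D$ is the shifted integral.

\subsubsection{The residues}
The mean of \eqref{eq:square} over $m$ is $c^{-1}\sum_{m\bmod c}\fc_c(m^2)=W^*(0,0;c)$. Hence
\[
\mathcal R(b)=\tilde\phi(1-s)(4\pi b)^{s-1}\zeta(1+s'-s)\frac{\zeta(2s-1)}{\zeta(2s)}.
\]
The mean over $n$ is $c^{-1}\sum_{n\bmod c}\fc_c((m+bn)^2)$. Use the notation from the proof of Lemma \ref{lem:decouple}, with $X=p^{-s'}$. Then
\[
\mathcal R'(b)=\frac{\tilde\phi(1-s')(4\pi b)^{s'-1}}{\zeta(s')}\sum_m\frac1{m^{1+s-s'}}\prod_pA_p\big((bx+my)^2\big).
\]
For $p\nmid b$, the factor $A_p$ equals $Z_p(0)=(1+X)/(1-pX^2)$. If $p^j\,\|\,b$ and $p^i\,\|\,m$, it equals
\[
\sum_{l\le2i}(pX)^l\quad\text{if }i<j,\qquad\sum_{l<2j}(pX)^l+(pX)^{2j}Z_p(0)\quad\text{if }i\ge j.
\]
So for $\Re s'\ge1/2$, the quotient $A_p/Z_p(0)$ is holomorphic and $\ll(j+1)p^{\min(i,j)}$, and it is independent of $i$ for $i\ge j$. Summing over $m$ we obtain
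\[
\mathcal R'(b)=\tilde\phi(1-s')(4\pi b)^{s'-1}\zeta(1+s-s')\frac{\zeta(2s'-1)}{\zeta(2s')}\,\Xi_b(s,s'),
\]
where $\Xi_b$ is holomorphic for $\Re s'\geq1/2$ and $\Xi_b\ll b^{|\Re(s-s')|+\eps}$. The poles of $\mathcal R$ and $\mathcal R'$ are cancelled by $P$. By \eqref{eq:mellin}, their contributions to \eqref{eq:M} are small.

\subsubsection{The shifted integral}
For $\Re z<0$ we have Hurwitz's formula
\[
\sum_{m\ge1}\frac{e(-\xi m)}{m^{z}}=\Gamma(1-z)\sum_{0\ne\xi'\in\xi+\Z}(2\pi i\xi')^{z-1}.
\]
Write the two dual variables as $j/c$ and $jb(d/c-x)$, with $j\in\Z\setminus\{0\}$ and $x\in(jb)^{-1}\Z$. Since $G$ is even in $j$, we get
\begin{equation}\label{eq:D}
\mathcal D(b)=b^{s'-1}\sum_{c,j\ge1}\ \sumst_{d\bmod c}\ \sum_{\substack{x\in(jb)^{-1}\Z\\x\ne d/c}}\frac{G(a,j;c)}{c^2}\Big(\frac jc\Big)^{s-1}\Big(j\Big|x-\frac dc\Big|\Big)^{s'-1}\Psi_{\operatorname{sgn}(x-d/c)}\Big(j^2\Big|x-\frac dc\Big|\Big),
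\end{equation}
where
\[
\Psi_\pm(y):=\sum_{\iota\in\{1,-1\}}\int_{(\sigma_0)}\frac{\tilde\phi(w)}{(4\pi)^{w}}\Gamma(1-s-w)\Gamma(1-s'-w)(2\pi i\iota)^{s+w-1}(\mp2\pi i\iota)^{s'+w-1}y^w\frac{dw}{2\pi i}.
\]
Any $\sigma_0<1-\max(\Re s,\Re s')$ may be used here. Take $\sigma_0=-21/4$ and use $G\ll c^{1/2}$. Then the terms of \eqref{eq:D} with a given $c$ have absolute sum $O_{b,T}(c^{-9/4})$, so the series converges absolutely.

The same integral defines $\Psi_\pm$ holomorphically for $\frac12+\eps\le\Re s,\Re s'\le5$. By \eqref{eq:mellin} and Stirling's formula,
\begin{equation}\label{eq:Psi}
y^l\Psi_\pm^{(l)}(y)\ll T(yT^2)^{\sigma_0}\qquad\text{for }-A\le\sigma_0\le1-\max(\Re s,\Re s')-\eps/2 .
\end{equation}

\subsection{Dualizing the sum over $c$}
The sum \eqref{eq:D} runs over pairs of distinct rationals $(d/c,x)$, modulo simultaneous translation by $\Z$. Write $x=d_1/c_1$ in lowest terms. We now reduce $d_1$ modulo $c_1$, and let $d/c$ run over all rationals other than $x$.

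Fix $\gamma_1=\left(\begin{smallmatrix}a_1&*\\c_1&d_1\end{smallmatrix}\right)\in\Gamma$, and write $\gamma=\pm\gamma_2\gamma_1$, where $\gamma_2$ has bottom row $(c_2,d_2)$ with $c_2>0$. Put
\[
X:=\frac{a_1}{c_1}+\frac{d_2}{c_2},\qquad\theta:=\frac j{c_1}.
\]
Then $(c_2,d_2)$ runs over all coprime pairs with $c_2>0$ and $X\ne0$, and
\[
c=c_1c_2|X|,\qquad x-\frac dc=\frac1{c_1^2X}.
\]
The condition $x\in(jb)^{-1}\Z$ becomes $\theta\in b^{-1}\Z$.

Comparing the arguments of the automorphy factors gives $\rho(\gamma)=\epsilon(X)\rho(\gamma_2)\rho(\gamma_1)$, with $\epsilon(X)=1$ for $X>0$ and $\epsilon(X)=i$ for $X<0$. By \eqref{eq:rho},
\[
\frac{G(a,j;c)}{(2ic)^{1/2}}=\rho_{0,j}(\gamma)e\Big(-\frac{dj^2}{4c}\Big)=\epsilon(X)\,e\Big(\frac{\theta^2}{4X}\Big)e\Big(-\frac{d_1j^2}{4c_1}\Big)\sum_{\mu\bmod2}\rho_{0,\mu}(\gamma_2)\rho_{\mu,j}(\gamma_1).
\]
The summand of \eqref{eq:D} is therefore
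\[
\frac{2i\,\theta^{-1-s-s'}}{c_2^{1/2+s}c_1^{1/2+s'}}\,F\Big(\frac X{\theta^2}\Big)e\Big(-\frac{d_1j^2}{4c_1}\Big)\sum_{\mu\bmod 2}\rho_{0,\mu}(\gamma_2)\rho_{\mu,j}(\gamma_1),
\]
where
\[
F(X):=(2i)^{-1/2}\epsilon(X)|X|^{1/2-s-s'}e\Big(\frac1{4X}\Big)\Psi_{\operatorname{sgn}X}\Big(\frac1{|X|}\Big).
\]
By \eqref{eq:Psi}, $F$ extends smoothly by $F(0)=0$. Moreover, for $\frac12+\eps\le\Re s,\Re s'\le5$,
\[
X^lF^{(l)}(X)\ll T^{2-2\Re(s+s')}\min\big((|X|/T^2)^A,(|X|/T^2)^{-1-\eps/2}\big).
\]
So $H(\kappa):=\int_\R F(X)e(\kappa X/4)dX$ is holomorphic in $s,s'$ in this region, and integration by parts gives
\begin{equation}\label{eq:H}
\kappa^lH^{(l)}(\kappa)\ll T^2(1+|\kappa|T^2)^{-A}.
\end{equation}

Replacing $d_2$ by $d_2+nc_2$ adds $n$ to $X$ and multiplies $\rho_{0,\mu}(\gamma_2)$ by $e(n\mu^2/4)$. By Poisson summation,
\[
\sum_{n\in\Z}e\Big(\frac{n\mu^2}4\Big)F\Big(\frac{X+n}{\theta^2}\Big)=\theta^2\sum_{D\equiv\mu^2\bmod4}e\Big(-\frac{Da_1}{4c_1}-\frac{Dd_2}{4c_2}\Big)H(D\theta^2).
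\]
The sums over $d_1\bmod c_1$ and $d_2\bmod c_2$ are now the two sums in \eqref{eq:salie}, and the sum over $c_2$ produces Zagier's $L$-series. Thus, with absolute convergence for $\Re s=5$ and $\Re s'=4$,
\[
\mathcal D(b)=\frac{b^{s'-1}}{\zeta(2s)}\sum_D\CL_D(s)\sum_{0<\theta\in b^{-1}\Z}\theta^{1-s-s'}H(D\theta^2)\sum_{c_1:\ c_1\theta\in\Z}\frac{W^*(D,c_1\theta;c_1)}{c_1^{s'}}.
\]

We insert this into \eqref{eq:M}, with $b_1$ in place of $b$. Write $\theta=g/b'$ in lowest terms, $b_1=db'$ and $c_1=ub'$. Apply Lemma \ref{lem:decouple} to the sum over $u$, write $b'=mn$, and replace $D$ by $Dm^2$. The contribution of $\mathcal D$ to \eqref{eq:M} becomes
\begin{equation}\label{eq:recip}
\sum_{b=hdmn}\frac{\varpi(d,mn)}{h^{s'}d^{1-s'}m^{1-s}n^{2-s-s'}}\sum_{\substack{g\ge1\\(g,mn)=1}}g^{1-s-s'}\sum_D\CL_{Dm^2}(s)\CL_D(s')\,W^*(D,g;n)H\Big(\frac{Dg^2}{n^2}\Big),
\end{equation}
where $\varpi(d,mn):=\prod_{p\mid d,\ p\nmid mn}(1+p^{-s'})$. This is the reciprocity formula from the sketch.

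\subsection{The term $D=0$}
For $(g,n)=1$ we have $W^*(0,g;n)=\mu^2(n)$. So the terms with $D=0$ in the two inner sums of \eqref{eq:recip} equal
\[
\mu^2(n)H(0)\zeta(2s-1)\zeta(2s'-1)\zeta(s+s'-1)\prod_{p\mid mn}(1-p^{1-s-s'}).
\]
All three poles are cancelled by $P$. By \eqref{eq:H}, this part of \eqref{eq:recip} is small.

\subsection{The terms $D\ne0$}
By \eqref{eq:H}, the rest of \eqref{eq:recip} converges absolutely throughout our region. Its only possible poles are simple ones at $s=1$ and $s'=1$, which are cancelled by $P$. We move to the final lines and sum against $\beta(b)b^{-1/2}$.

Fix $h,d,m$, and put
\[
E:=hdm\le2B,\qquad N:=B/E,\qquad K:=T^{\eps-2}N^2 .
\]
By \eqref{eq:H}, the terms with $|D|g^2>K$ are negligible. So we may assume $K\ge1$ and fix $g\le\sqrt K$ coprime to $m$. Then
\begin{equation}\label{eq:sizes}
\frac{g^2K}{N^2}\le\frac{K^2}{N^2}\lle1,\qquad\frac{N^2}K\le T^2,\qquad E^2K\lle R^2\lle T^2 .
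\end{equation}
We bring the sum over $n$ into the form of Lemma \ref{lem:weyl} in three steps.

First, $\varpi(d,mn)\one_{(n,g)=1}$ is a product over $p\mid dg$ of bounded functions of $\one_{p\mid n}$. It is therefore a linear combination of the functions $\one_{\ell\mid n}$ with $\ell\mid dg$, and the coefficients have absolute sum $\lle1$.

Second, if $E_1=(r,E)$, then $\fc_r(En)=\fc_{r/E_1}(n)\varphi(r)/\varphi(r/E_1)$, and $\varphi(r)/\varphi(r/E_1)\le E_1$. Hence
\[
\beta(En)=V\Big(\frac nN\Big)\sum_{E_1\mid E,\ E_1\le R}\frac{E_1}R\sum_{r\le R/E_1}\xi_{r,E_1}\fc_r(n),\qquad|\xi_{r,E_1}|\le1 .
\]

Third, by \eqref{eq:H} and Mellin inversion,
\[
V\Big(\frac nN\Big)\Big(\frac nN\Big)^{s+s'-5/2}H\Big(\frac{Dg^2}{n^2}\Big)=T^2\int_\R k_D(y)\,V_y\Big(\frac nN\Big)dy,\qquad k_D(y)\ll(1+|y|)^{-A},
\]
uniformly in $D$ and $g$. Here $V_y(x)$ is $x^{iy}$ times a fixed smooth function supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$.

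We apply Lemma \ref{lem:weyl} with $N$ and $R/E_1$ in place of $B$ and $R$. Together with \eqref{eq:sizes} it gives
\begin{multline*}
\sum_{|D|\le K}\Big|\frac{E_1}R\sum_{\ell\mid n}V_y\Big(\frac nN\Big)W^*(D,g;n)\sum_{r\le R/E_1}\xi_{r,E_1}\fc_r(n)\Big|^2\\
\lle(1+|y|)^{10}\,N\,\frac{E_1^2K+R^2}{R^2}\,T^2\lle(1+|y|)^{10}NT^2 .
\end{multline*}
By Lemma \ref{lem:HB} and Cauchy--Schwarz,
\[
\sum_{0<|D|\le K/g^2}|\CL_{Dm^2}(s)\CL_D(s')|^2\lle\frac{N^2}{g^2T^2}.
\]
The remaining factors in \eqref{eq:recip}, together with $b^{-1/2}$, are $\lle E^{-1}N^{-3/2}$. By Cauchy--Schwarz in $D$, the terms with given $h,d,m,g$ therefore contribute
\[
\lle\frac1{EN^{3/2}}\cdot T^2\cdot\frac N{gT}\cdot N^{1/2}T=\frac{T^2}{hdmg}.
\]
The sum over $hdm\le2B$ and $g\le\sqrt K$ is $\lle T^2$. This proves Proposition \ref{prop:twist}, and with it Theorem \ref{thm:main}.\qed

\begin{thebibliography}{DFI95}
\bibitem[BF26]{BF26} O. Balkanova and D. Frolenkov, \emph{Non-vanishing of symmetric square $L$-functions in the weight aspect}, arXiv:2609.09942.
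\bibitem[DK18]{DK18} S. Das and R. Khan, \emph{The third moment of symmetric square $L$-functions}, Q. J. Math. 69 (2018).
\bibitem[DFI95]{DFI95} W. Duke, J. Friedlander and H. Iwaniec, \emph{Equidistribution of roots of a quadratic congruence to prime moduli}, Ann. of Math. 141 (1995).
\bibitem[GJ78]{GJ78} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).
\bibitem[HB95]{HB95} D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995).
\bibitem[HL94]{HL94} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994).
\bibitem[Iw90]{Iw90} H. Iwaniec, \emph{Small eigenvalues of Laplacian for $\Gamma_0(N)$}, Acta Arith. 56 (1990).
\bibitem[IK04]{IK04} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
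\bibitem[IM01]{IM01} H. Iwaniec and P. Michel, \emph{The second moment of the symmetric square $L$-functions}, Ann. Acad. Sci. Fenn. Math. 26 (2001).
\bibitem[Kh10]{Kh10} R. Khan, \emph{Non-vanishing of the symmetric square $L$-function at the central point}, Proc. London Math. Soc. 100 (2010).
\bibitem[KY23]{KY23} R. Khan and M. P. Young, \emph{Moments and hybrid subconvexity for symmetric-square $L$-functions}, J. Inst. Math. Jussieu 22 (2023).
\bibitem[Ko85]{Ko85} W. Kohnen, \emph{Fourier coefficients of modular forms of half-integral weight}, Math. Ann. 271 (1985).
\bibitem[La15]{La15} J. W. C. Lam, \emph{The second moment of the central values of the symmetric square $L$-functions}, Ramanujan J. 38 (2015).
\bibitem[Lu12]{Lu12} W. Luo, \emph{Central values of the symmetric square $L$-functions}, Proc. Amer. Math. Soc. 140 (2012).
\bibitem[LS95]{LS95} W. Luo and P. Sarnak, \emph{Quantum ergodicity of eigenfunctions on $\mathrm{PSL}_2(\Z)\backslash\mathbb H^2$}, Publ. Math. IH\'ES 81 (1995).
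\bibitem[Sh75]{Sh75} G. Shimura, \emph{On the holomorphy of certain Dirichlet series}, Proc. London Math. Soc. 31 (1975).
\bibitem[Yo11]{Yo11} M. P. Young, \emph{The fourth moment of Dirichlet $L$-functions}, Ann. of Math. 173 (2011).
\bibitem[Yo23]{Yo23} M. P. Young, \emph{On the spectral large sieve inequality for symmetric-squares}, Forum Math. 35 (2023).
\bibitem[Yo24]{Yo24} M. P. Young, \emph{The large sieve for self-dual Eisenstein series of varying levels}, Acta Arith. (2024), arXiv:2208.03358.
\bibitem[Za77]{Za77} D. Zagier, \emph{Modular forms whose Fourier coefficients involve zeta-functions of quadratic fields}, in: Modular functions of one variable VI, Lecture Notes in Math. 627, Springer, 1977.
\end{thebibliography}

\end{document}
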